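\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\CP{\C P}
\def\cO{\mathcal O}
\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The geography of curves with one Puiseux pair]{The geography of unicuspidal plane curves with one Puiseux pair, in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heegaard Floer homology gives inequalities that the singularities of a cuspidal curve in $\CP^2$ must satisfy. Borodzik, Hedden and Livingston asked whether these suffice for the existence of a smooth surface with the given singularities. For a single cusp with one Puiseux pair $(p,q)$, where $1<q/p\le 64/9$, we prove that they suffice for the existence of a complex algebraic curve, in every degree and genus. Apart from one known family of rational curves, the degrees that occur are exactly the integers $d\ge p\,c(q/p)$, where $c$ is the Fibonacci staircase of McDuff and Schlenk. This determines all triples $(p,q;d)$ realized by unicuspidal curves of genus $g\ge1$ and degree $d\ge 96g+125$. For larger ratios we find the least degree up to an error of order $\sqrt{q/p}$, in terms of a Waldschmidt constant that is known when $q/p>9$.
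\end{abstract}
\maketitle

\section{Curves with one cusp}

Fix coprime integers $2\le p<q$. We say that an algebraic curve in $\CP^2$ has \emph{type $(p,q;d)$} if it has degree $d$ and exactly one singular point, whose link is the torus knot $T(p,q)$. Such a curve is a topologically embedded surface of genus
\begin{equation}\label{eq:genus}
g=\frac{(d-1)(d-2)}2-\frac{(p-1)(q-1)}2 .
\end{equation}
The geography problem asks which types occur.

So far the problem has been studied one genus at a time. It was solved for $g=0$ in \cite{FLMN2}, and for $g=1$ and $d>33$ by Borodzik, Hedden and Livingston \cite{BHL}. Bodn\'ar, Celoria and Golla \cite{BCG} showed that, for fixed $g\ge1$, all but finitely many types satisfy $p+q=3d$. They also constructed infinite families when $g$ is a triangular number. Our aim is to treat all genera at once.

The main obstruction in \cite{BHL,BCG} comes from Heegaard Floer homology. Let $S$ be the semigroup generated by $p$ and $q$, and let $R(u)=\#(S\cap[0,u))$. If a curve of type $(p,q;d)$ exists, then
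\begin{equation}\label{eq:HF}
0\le R(jd-2b+1)-\frac{(j+1)(j+2)}2+b\le g
\qquad(1\le j\le d-2,\ \ 0\le b\le g).
\end{equation}
As explained in \cite[Section 1]{BHL}, these inequalities also hold for \emph{$C^\infty$ curves of type $(p,q;d)$}. By this we mean an injective smooth map to $\CP^2$, of degree $d$, from a closed oriented surface of genus \eqref{eq:genus}, which is an immersion except at one point, where it is given in oriented charts by $s\mapsto(s^p,s^q)$. Question 4 of \cite{BHL} asks whether the inequalities and the genus formula characterize the singularities of $C^\infty$ curves. We show that, over a wide range, they characterize even the algebraic ones.

The answer involves a function from symplectic geometry. Let $c(t)$ be the infimum of the capacities of four-balls into which the ellipsoid $E(1,t)$ embeds symplectically. Let $\phi_k$ be the Fibonacci numbers, with $\phi_{-1}=1$, $\phi_0=0$, $\phi_1=1$, and let $\tau=(1+\sqrt5)/2$. McDuff and Schlenk \cite{MSch} proved that, with $k$ running over the odd integers $\ge-1$,
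\begin{equation}\label{eq:stairs}
c(t)=\begin{cases}
\phi_k\,t/\phi_{k+2}, & (\phi_{k+2}/\phi_k)^2\le t\le \phi_{k+4}/\phi_k,\\
\phi_{k+4}/\phi_{k+2}, & \phi_{k+4}/\phi_k\le t\le(\phi_{k+4}/\phi_{k+2})^2,\\
(t+1)/3, & \tau^4\le t\le 7,\\
8/3, & 7\le t\le 64/9 .
\end{cases}
\end{equation}
These intervals cover $[1,64/9]$.

\begin{thm}\label{thm:main}
Let $2\le p<q$ be coprime and let $d$ be a positive integer. Assume that $q/p\le 64/9$ or that $p+q\le 3d$. Then the following are equivalent.
\begin{itemize}
\item[(a)] There is a complex algebraic curve of type $(p,q;d)$.
\item[(b)] There is a $C^\infty$ curve of type $(p,q;d)$.
\item[(c)] The integer $g$ in \eqref{eq:genus} is non-negative and the inequalities \eqref{eq:HF} hold.
\item[(d)] Either $d\ge p\,c(q/p)$, or $(p,q;d)=(\phi_{k-2},\phi_{k+2};\phi_k)$ for an odd $k\ge5$.
\end{itemize}
\end{thm}

Some hypothesis is needed. Orevkov's rational curve of type $(6,43;16)$ does not satisfy (d), so $64/9\approx7.11$ cannot be replaced by $43/6\approx7.17$; see \cite{Or,FLMN2}. The types $(p,9p+1;3p)$ with $p\ge11$ satisfy (c) but not (a) \cite[Section 9.2]{BHL}. However, the hypothesis is automatic once the degree exceeds a linear function of the genus.

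\begin{thm}\label{thm:class}
Suppose that the integer $g$ in \eqref{eq:genus} satisfies $g\ge1$ and $d\ge 96g+125$. Then an algebraic curve of type $(p,q;d)$ exists if and only if $q/p\le64/9$ and $d\ge p\,c(q/p)$.
\end{thm}

For larger ratios we obtain an approximate answer. Local coordinates $(x,y)$ at a point of $\CP^2$ define a monomial valuation $\nu$ with $\nu(x)=p$ and $\nu(y)=q$. For $t=q/p$ put
\[
\mu(t)=\inf_{(x,y)}\ \sup_F\ \frac{\nu(F)}{p\deg F},
\]
where $F$ runs over the non-constant homogeneous polynomials. This is the Waldschmidt constant of a very general quasimonomial valuation, studied in \cite{DHKRS}. Tevelev \cite{Te}, using the method of OpenAI's proof of Nagata's conjecture \cite{OAI}, shows that $\mu(t)=\sqrt t$ for $t>9$.

\begin{thm}\label{thm:large}
Let $2\le p<q$ be coprime and let $t=q/p$. An algebraic curve of type $(p,q;d)$
\begin{itemize}
\item[(i)] exists if $d>(p+1+1/t)\,\mu(t)-2$;
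\item[(ii)] does not exist if $d<p\,\mu(t)-\sqrt{3t}$.
\end{itemize}
In particular, if $q>9p$, such a curve exists for every $d\ge\sqrt{pq}+\sqrt{q/p}$.
\end{thm}

We build on several earlier ideas. The function $\mu$ was computed on $[1,64/9]$ in \cite{DHKRS}, using a nodal cubic and anticanonical surfaces, and it agrees with $c$ there. That result is asymptotic in the degree, whereas Theorem~\ref{thm:main} requires a smooth curve in one given primitive class on the resolution. McDuff and Siegel \cite{MS1,MS2} relate the staircase to \emph{rational} curves with a cusp at the node of a cubic. Their curves with $p+q=3d$, which usually have further singular points, settle many cases of the problem of finding the least degree of a curve with a $(p,q)$ cusp \cite[Problem 1.0.5, Corollary C]{MS2}. Evans \cite{Ev} uses cuspidal curves to bound weighted Seshadri constants, and the proof of Theorem~\ref{thm:large}(ii) is the same B\'ezout argument. The Cremona transformation in Section~\ref{sec:orevkov} is due to Orevkov \cite{Or}.

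We do not solve the geography problem completely. We have no exact criterion when $q/p>64/9$ and $p+q>3d$, and we do not treat several cusps or several Puiseux pairs. By Theorem~\ref{thm:large}, a positive answer to the following question would make the staircase the right answer, up to a bounded error, on the interval $(64/9,9)$ as well.

\begin{question}
Is $\mu(t)=c(t)$ for $64/9<t<9$?
\end{question}

For $t\ge 8+\frac1{36}$ this is a conjecture of \cite{DHKRS}.

\section{Overview and notation}

In Theorem~\ref{thm:main}, the implication (a)$\Rightarrow$(b) follows by isotoping the curve near its cusp to the standard model, and (b)$\Rightarrow$(c) is the result of \cite{BHL} quoted above. We prove (c)$\Rightarrow$(d) in Section~\ref{sec:semigroup}. The Fibonacci types in (d) are realized by rational curves \cite[Theorem 1.1]{FLMN2}. The remaining curves are constructed in Sections~\ref{sec:cubic} and~\ref{sec:orevkov}. The point of the construction is that, when the cusp is placed at the node of a cubic, the Heegaard Floer inequalities force the class of the desired curve to be nef.

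Throughout, $T_j=(j+1)(j+2)/2$. We often use \eqref{eq:genus} in the form
\begin{equation}\label{eq:square}
d^2-pq=2g-1+(3d-p-q).
\end{equation}

\subsection{Lattice points and the staircase}
Let
\[
\Lambda(u)=\#\{(a,b)\in\Z_{\ge0}^2\colon ap+bq\le u\}.
\]
McDuff \cite[Theorem 1.1]{Mc} proved that the interior of $E(p,q)$ embeds symplectically in $E(p',q')$ if and only if the numbers $ap+bq$, listed in increasing order with repetitions, are termwise at most the numbers $ap'+bq'$. Taking $p'=q'=d$ gives the following statement; see also \cite{MSch}.

\begin{theorem}[McDuff, McDuff--Schlenk]\label{thm:mcduff}
We have $d\ge p\,c(q/p)$ if and only if
\begin{equation}\label{eq:L}
\Lambda(jd)\ge T_j\quad\text{for all integers } j\ge0 .
\end{equation}
\end{theorem}

The case $j=3$ will be used twice.

\begin{lemma}\label{lem:three}
If $\Lambda(3d)\ge10$, then $p+q\le3d$ or $8p\le 3d$.
\end{lemma}
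\begin{proof}
Otherwise $\Lambda(3d)$ counts at most the nine pairs $(0,0),(1,0),\dots,(7,0),(0,1)$.
\end{proof}

\subsection{The resolution of a cusp}\label{ss:res}
Choose local coordinates $(x,y)$ at a point $z_0\in\CP^2$, and let $\nu$ be the monomial valuation defined above. Let $\pi\colon Y\to\CP^2$ be the minimal embedded resolution of the branch $y^p=x^q$. Write $H$ for the pull-back of a line, $K$ for the canonical class of $Y$, and $e_1,\dots,e_n$ for the total transforms of the exceptional curves. Let $m_1,\dots,m_n$ be the multiplicities of the branch at the centers of the blow-ups. Put
\[
W=\sum m_ie_i,\qquad A=dH-W .
\]
We use the following standard facts; see \cite{Ca}.

\begin{enumerate}
\item Every center is a node of the reduced total transform of $xy=0$. The order of vanishing along the last exceptional curve $E$ is $\nu$. The coefficients of $E$ in $W$ and in the relative canonical divisor $K_\pi$ are $pq$ and $p+q-1$.
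\item We have $A\cdot E=1$, and $A\cdot E'=0$ for every other exceptional curve $E'$. Moreover $A^2=d^2-pq$ and $-K\cdot A=3d-p-q+1$.
\item If $B\sim jH-\sum b_ie_i$ is the strict transform of a plane curve $F=0$, then $W\cdot B=\sum m_ib_i=\nu(F)$. This is also the coefficient of $E$ in $\sum b_ie_i$.
\item A branch whose strict transform meets the exceptional divisor transversally at a point lying only on $E$ has link $T(p,q)$. Every branch with this link arises in this way for suitable coordinates.
\end{enumerate}

By (2) and (4), a smooth irreducible member of $|A|$ maps to a curve of type $(p,q;d)$.

\section{From semigroups to the staircase}\label{sec:semigroup}

Condition \eqref{eq:L} concerns all $j$, while \eqref{eq:HF} stops at $j=d-2$. The genus formula supplies the missing inequalities.

\begin{lemma}\label{lem:extend}
Assume condition {\rm(c)} of Theorem~\ref{thm:main}. Then $\Lambda(jd)\ge T_j$ for $0\le j\le d-1$. If in addition $pq\le d^2$, then \eqref{eq:L} holds.
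\end{lemma}
\begin{proof}
Each element of $S$ has exactly one expression $ap+bq$ with $0\le a<q$ and $b\ge0$. Separating the pairs with $a<q$ from those with $a\ge q$, we get
\begin{equation}\label{eq:rec}
\Lambda(u)=R(u+1)+\Lambda(u-pq).
\end{equation}
The semigroup $S$ has $(p-1)(q-1)/2$ gaps. Since $g\ge0$, it follows that for every $j\ge0$
\begin{equation}\label{eq:gaps}
R(jd+1)\ge jd+1-\frac{(d-1)(d-2)}2=T_j-T_{j-d}.
\end{equation}

The inequality $R(jd+1)\ge T_j$ is trivial for $j=0$. For $1\le j\le d-2$ it is part of \eqref{eq:HF} with $b=0$. For $j=d-1$ it is \eqref{eq:gaps}, because $T_{-1}=0$. Together with \eqref{eq:rec}, this proves the first claim.

Now let $pq\le d^2$ and $j\ge d$. By \eqref{eq:rec}, \eqref{eq:gaps} and induction on $j$,
\[
\Lambda(jd)\ge R(jd+1)+\Lambda((j-d)d)\ge (T_j-T_{j-d})+T_{j-d}=T_j.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:necessary}
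Under the hypotheses of Theorem~\ref{thm:main}, {\rm(c)} implies {\rm(d)}.
\end{proposition}
\begin{proof}
If $pq\le d^2$, apply Lemma~\ref{lem:extend} and Theorem~\ref{thm:mcduff}.

Suppose that $pq>d^2$. The only triple with $g\ge0$ and $d\le3$ is $(2,3;3)$, so $d\ge4$. Lemmas~\ref{lem:extend} and~\ref{lem:three} then give $p+q\le3d$ or $8p\le3d$. If $p+q>3d$, we would have both $8p\le 3d$ and, by hypothesis, $q\le 64p/9$. This would give $pq\le(8p/3)^2\le d^2$. Hence $p+q\le3d$.

The left side of \eqref{eq:square} is negative, so $g=0$, $p+q=3d$ and $pq=d^2+1$. Therefore $(q-p)^2=5d^2-4$. The positive solutions of this Pell equation are $d=\phi_k$ and $q-p=\phi_{k+2}-\phi_{k-2}$, with $k$ odd. Since $3\phi_k=\phi_{k-2}+\phi_{k+2}$, we obtain $(p,q)=(\phi_{k-2},\phi_{k+2})$. Finally, $p\ge2$ forces $k\ge5$.
\end{proof}

\section{Construction of curves: the nodal cubic}\label{sec:cubic}

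\begin{theorem}\label{thm:cubic}
If $p+q\le3d$ and \eqref{eq:L} holds, then there is an algebraic curve of type $(p,q;d)$.
\end{theorem}

\subsection{Positivity of the class $A$}
The next lemma holds for any choice of coordinates. It runs the dimension count of \cite[Proposition 2]{FLMN1} backwards.

\begin{lemma}\label{lem:colength}
Assume \eqref{eq:L}. If $B\subset Y$ is the strict transform of a plane curve and $B^2\ge K\cdot B$, then $A\cdot B\ge0$.
\end{lemma}
\begin{proof}
Write $B\sim jH-\sum b_ie_i$, with $b_i\ge0$, and let $I=\pi_*\cO_Y(-\sum b_ie_i)$. Imposing multiplicity $b_i$ at the $i$th center takes at most $b_i(b_i+1)/2$ linear conditions. The colength of $I$ is therefore at most
\[
\sum\frac{b_i(b_i+1)}2=\frac{j(j+3)}2-\frac{B^2-K\cdot B}2\le T_j-1 .
\]
Every $f\in I$ has $\nu(f)\ge\sum m_ib_i=jd-A\cdot B$. If $A\cdot B<0$, then $I$ lies in the ideal $\{f\colon\nu(f)>jd\}$. This ideal has colength $\Lambda(jd)\ge T_j$, a contradiction.
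\end{proof}

Now let $\Gamma$ be an irreducible cubic with a node at $z_0$. Choose the coordinates so that $\Gamma$ is locally $xy=0$. Let $D\subset Y$ be the reduced total transform of $\Gamma$. Only nodes are blown up, so $D$ is a cycle of smooth rational curves and $D\sim-K$. The surface $Y\setminus D\cong\CP^2\setminus\Gamma$ is affine, so every complete curve in $Y$ meets $D$.

\begin{lemma}\label{lem:nef}
If $p+q\le3d$ and \eqref{eq:L} holds, then $A$ is nef.
\end{lemma}
\begin{proof}
The class $A$ is non-negative on the exceptional curves. On the strict transform of $\Gamma$ it has degree $3d-\nu(xy)=3d-p-q\ge0$. Any other irreducible curve $B$ meets $D$ properly, so $K\cdot B\le-1$. By adjunction $B^2+K\cdot B\ge-2$, and hence $B^2-K\cdot B\ge0$. Lemma~\ref{lem:colength} gives $A\cdot B\ge0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cubic}}
We must find a smooth irreducible member of $|A|$.

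Suppose first that $p+q<3d$, so that $-K\cdot A\ge2$. By a theorem of Harbourne \cite[Theorem III.1(a)]{Hb}, a nef class of anticanonical degree at least $2$ on a smooth projective rational surface with $|-K|\ne\emptyset$ is base point free. A general member of $|A|$ is therefore smooth. If $A^2>0$, it is connected. If $A^2=0$, it is a union of general fibers of a fibration with connected fibers, and $A\cdot E=1$ shows that there is only one fiber. In both cases it is irreducible.

Suppose now that $p+q=3d$. Then $A$ has degree $1$ on $E$ and degree $0$ on the other components of $D$. By \eqref{eq:square}, $A^2=2g-1$. Since $A$ is nef, $g\ge1$ and $A$ is big. The Kawamata--Viehweg theorem gives $H^1(A-D)=H^1(K+A)=0$. Thus every section of $A|_D$ extends to $Y$.

The components of $D$ other than $E$ form a chain of rational curves on which $A$ is trivial. A nowhere vanishing section on this chain prescribes nonzero values at the two points where the chain meets $E$. These values extend to a section of $\cO_E(1)$, whose single zero $z$ is a smooth point of $D$. Extending to $Y$, we obtain $C\in|A|$ that meets $D$ only at $z$, with intersection number one. Every component of $C$ meets $D$. Hence $C$ is reduced and irreducible, and it is smooth at $z$.

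By adjunction, $C$ has arithmetic genus $g\ge1$ and $\cO_C(C)\cong\omega_C(z)$. The dualizing sheaf of an integral Gorenstein curve of positive arithmetic genus is globally generated \cite[Theorem 1.6]{Ht}. Since $H^1(\cO_Y)=0$, all sections of $\cO_C(C)$ extend to $Y$. So $|A|$ has no base point other than $z$. By Bertini's theorem a general member is smooth away from $z$. Like $C$, it contains no component of $D$ and has intersection number one with $D$. It is therefore irreducible and smooth everywhere.\qed

\section{Construction of curves: Orevkov's transformation}\label{sec:orevkov}

When $p+q>3d$, the class $A$ is negative on the cubic used above. We then let the cusp follow a branch of the cubic for only seven blow-ups.

\begin{theorem}\label{thm:orevkov}
If $8p\le3d<p+q$ and $9q\le64p$, then there is an algebraic curve of type $(p,q;d)$.
\end{theorem}

Put $e=3d-8p$ and $h=q-7p$. The hypotheses become
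\[
0\le e<h,\qquad 9h\le p .
\]
Also $\gcd(p,h)=1$ and $e\equiv p\pmod 3$. The case $e=0$, $h=1$ gives the curves of type $(3n,21n+1;8n)$ in \cite[Section 8]{BCG}.

\subsection{The surface}
Let $\Gamma$ and $(x,y)$ be as in Section~\ref{sec:cubic}. Let $\rho\colon V\to\CP^2$ be the blow-up of the node and of the next six infinitely near points on the branch $y=0$. In this section $H$, $K$ and $e_i$ refer to $V$, and $D\sim-K$ is the reduced total transform of $\Gamma$ in $V$. It is a cycle
\[
F_0,F_1,\dots,F_6,F_7
\]
with self-intersections $-1,-2,\dots,-2,-1$. Here $F_0$ is the strict transform of $\Gamma$, and $F_i$ is that of the $i$th exceptional curve. The class $-K$ is non-negative on every $F_i$ and $K^2=2$, so $-K$ is nef and big.

Contracting $F_0,F_1,\dots,F_6$ in turn gives a second morphism $\sigma\colon V\to\CP^2$, which maps $F_7$ onto a nodal cubic $\Gamma'$. Let $H'$ be the pull-back of a line under $\sigma$. It has degree $3$ on $F_7$ and degree $0$ on the other $F_i$. It follows that $H'=8H-3\sum e_i$, and so $H+H'=-3K$. The relative canonical divisor $K_\sigma\sim K+3H'$ is effective and supported on $F_0\cup\dots\cup F_6$.

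We look for our curve in the class
\[
L=dH-p\sum_{i=1}^7e_i=\tfrac13\,(eH+pH').
\]
It has degree $e$ on $F_0$, degree $p$ on $F_7$, and degree $0$ on $F_1,\dots,F_6$.

Let $z\in F_7$ be the preimage of a smooth inflection point of $\Gamma'$. Let $Q\in|H'|$ be the preimage of the tangent line at that point. This line meets $\Gamma'$ nowhere else, so $Q|_D=3z$. For a suitable constant $a$, the functions
\[
u=y/x^7-a,\qquad v=x
\]
are coordinates centered at $z$, in which $D$ is $v=0$. Give $u$ weight $h$ and $v$ weight $p$. The \emph{initial form} of a germ at $z$ is its part of lowest weight.

\subsection{Two kinds of members of $|L|$}

\begin{lemma}\label{lem:C1}
There is a curve $C_1\in|L|$ with $C_1|_D=pz+w_1+\dots+w_e$, where the $w_i$ are distinct smooth points of $D$ on $F_0$, and whose initial form at $z$ is a nonzero multiple of $u^p$.
\end{lemma}
\begin{proof}
Write $e=3\alpha+\gamma$ and $p=3\beta+\gamma$ with $\gamma\in\{0,1,2\}$. Then
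\[
L=\beta H'+M,\qquad M=\alpha H-\gamma K .
\]
We claim that some $G\in|M|$ satisfies $G|_D=\gamma z+w_1+\dots+w_e$. If $e=0$, take $G=0$.

If $e>0$, then $M$ is nef and big. Hence $H^1(M-D)=0$, and it suffices to construct a suitable section of $M|_D$. On the chain $F_1\cup\dots\cup F_7$ take a section with divisor $\gamma z$. Choose a coordinate $w$ on $F_0$ in which the two nodes of $D$ are $0$ and $\infty$. An extension over $F_0$ is a polynomial in $w$ of degree $e$ with prescribed nonzero constant and leading coefficients. Setting all other coefficients equal to zero gives $e$ distinct nonzero roots. This proves the claim.

Put $C_1=\beta Q+G$. On $v=0$, the local equations of $Q$ and $G$ vanish at $z$ to orders $3$ and $\gamma$. Every monomial divisible by $v$ has weight at least $p>3h$. So the initial forms of $Q$ and $G$ are nonzero multiples of $u^3$ and $u^\gamma$, and that of $C_1$ is a nonzero multiple of $u^{3\beta+\gamma}=u^p$.
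\end{proof}

\begin{lemma}\label{lem:C2}
The number $r=(8e+p-9h)/3$ is a non-negative integer, and
\[
hD+(h-e)K_\sigma+N\in|L|\qquad\text{for every }N\in|rH'| .
\]
\end{lemma}
\begin{proof}
The first claim follows from $e\equiv p\pmod3$ and $9h\le p$. The divisor is effective because $h>e$. Its class is
\[
-eK+(3h-3e+r)H'=\tfrac e3\,(H+H')+\tfrac{p-e}3\,H'=L.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orevkov}]
Let $C$ be a general member of the linear system spanned by $C_1$ and the divisors of Lemma~\ref{lem:C2}. The common zero set of the latter divisors is $D$, because $|rH'|$ is base point free. Hence the base points of the system are $z,w_1,\dots,w_e$, and $C|_D=C_1|_D$. By Bertini's theorem, $C$ is smooth away from the base points. It is smooth at each $w_i$, since its local intersection number with $D$ there is one.

For general $N$, the divisor of Lemma~\ref{lem:C2} is given near $z$ by $v^h$ times a unit. The initial form of $C$ at $z$ is therefore $\lambda u^p+\lambda'v^h$ with $\lambda\lambda'\ne0$. Since $\gcd(p,h)=1$, the germ of $C$ at $z$ is a single reduced branch, on which $u$ has order $h$ and $v$ has order $p$.

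The curve $C$ meets the exceptional locus $F_1\cup\dots\cup F_7$ of $\rho$ only at $z$. Thus $\rho(C)$ has degree $d$, is smooth away from $z_0$, and has one branch at $z_0$. On this branch the coordinate $x=v$ has order $p$, and the coordinate $y-ax^7=uv^7$ has order $7p+h=q$. Its link is therefore $T(p,q)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It remains to construct a curve when $d\ge p\,c(q/p)$. By Theorem~\ref{thm:mcduff}, condition \eqref{eq:L} holds. If $p+q\le3d$, apply Theorem~\ref{thm:cubic}. Otherwise $9q\le64p$ by hypothesis and $8p\le3d$ by Lemma~\ref{lem:three}, so Theorem~\ref{thm:orevkov} applies.\qed

\section{Examples}

\subsection{Three obstructed types}
The types $(4,7;6)$, $(4,9;7)$ and $(5,11;9)$ are ruled out in \cite[Section 8]{BHL}. We have $c(7/4)=7/4$ and $c(9/4)=c(11/5)=2$. So these three cusps occur on unicuspidal curves exactly in the degrees $d\ge7$, $d\ge8$ and $d\ge10$, respectively.

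The gap between the genus formula and the true answer can be large. For $(p,q)=(100,201)$ the genus formula allows every $d\ge143$, but curves exist exactly for $d\ge200$.

\subsection{A curve of genus one and degree 15}
The type $(6,37;15)$ is one of the exceptional cases of \cite[Theorem 9.1]{BHL} for which no curve is constructed there. Since $c(37/6)=5/2$, it is realized.

\subsection{The case $p+q=3d$}
Fix $g\ge1$. If $p+q=3d$, then \eqref{eq:square} gives
\[
\frac{(p+q)^2}{pq}=\frac{9d^2}{d^2-2g+1}.
\]
Hence $q/p>\tau^4$, and $q/p$ tends to $\tau^4$ as $d$ grows. For large $d$, formula \eqref{eq:stairs} gives $p\,c(q/p)=(p+q)/3=d$, and the type is realized. This answers \cite[Question 8.14]{BCG} affirmatively.

\subsection{A curve with $p+q>3d$}
For $(p,q)=(19,135)$ the least degree is $\lceil 8\cdot19/3\rceil=51$. The curve has genus $19$. It comes from Theorem~\ref{thm:orevkov} with $e=1$ and $h=2$.

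\section{Curves of small genus}

We use the following consequence of the Bogomolov--Miyaoka--Yau inequality, proved in \cite[Section 9]{BHL} following \cite{Or}. An algebraic curve of type $(p,q;d)$ and genus $g\ge1$ satisfies
\begin{equation}\label{eq:BMY}
p+q-\lfloor q/p\rfloor-3\le 3d+4g-5 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The Fibonacci types in Theorem~\ref{thm:main}(d) have genus zero. It therefore suffices to show that there is no curve with $g\ge1$, $d\ge96g+125$ and $q/p>64/9$. Suppose there is one. Put $X=\sqrt{pq}$ and $\theta=\sqrt{q/p}$, so that
\[
8/3<\theta\le X/2,\qquad p+q=X(\theta+1/\theta)>3X .
\]
By \eqref{eq:square}, $d^2-X^2<2g+3(d-X)$. That is, $(d-X)(d+X-3)<2g$. Since $X>3$, we get $d-X<2g/d<1/48$. In particular $X>8$.

Next we have the identity
\[
p+q-\frac qp-\Bigl(\frac{73}{24}X-\frac{64}9\Bigr)
=\Bigl(\theta-\frac83\Bigr)\Bigl[X\Bigl(1-\frac3{8\theta}\Bigr)-\theta-\frac83\Bigr].
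\]
The term in square brackets is at least $\frac{55}{64}X-\frac12X-\frac83$, which is positive for $X>8$. Combining this with \eqref{eq:BMY} gives
\[
3d+4g-2\ \ge\ p+q-\frac qp\ >\ \frac{73}{24}\Bigl(d-\frac1{48}\Bigr)-\frac{64}9 .
\]
Hence $d<96g+125$, a contradiction.
\end{proof}

\section{Cusps of arbitrary ratio}

We return to the notation of Section~\ref{ss:res} and prove Theorem~\ref{thm:large}.

\subsection{Existence}
Put $\kappa=(pq+p+q)/pq$. The hypothesis of (i) says that $d+2>\kappa p\,\mu(t)$. Choose coordinates and a rational number $\lambda$ such that $d+2>\kappa\lambda$ and $\nu(F)\le\lambda\deg F$ for all $F$. By facts (2) and (3), the class $\lambda H-W$ is nef. Therefore the $\Q$--divisor
\[
(d+2)H-\kappa W=\kappa(\lambda H-W)+(d+2-\kappa\lambda)H
\]
is nef and big. Its fractional part has simple normal crossing support, so the Kawamata--Viehweg theorem gives
\[
H^1\bigl(Y,\ (d-1)H+K_\pi-\lfloor\kappa W\rfloor\bigr)=0 .
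\]
Let $J=\pi_*\cO_Y(K_\pi-\lfloor\kappa W\rfloor)$. This is an ideal sheaf of finite colength, and the Leray spectral sequence gives $H^1(\CP^2,J(d-1))=0$.

The coefficient of $E$ in $\lfloor\kappa W\rfloor-K_\pi$ is $pq+1$. So $J$ is contained in the ideal sheaf $I=\{f\colon\nu(f)>pq\}$. As $I/J$ has finite length, $H^1(I(d-1))=0$. Also $H^2(I(d-2))=H^2(\cO(d-2))=0$. By Castelnuovo--Mumford regularity, $I(d)$ is globally generated and $H^1(I(d))=0$.

The last vanishing provides a form $F_0$ of degree $d$ which, in a local trivialization, is congruent to $y^p-x^q$ modulo $I$. Let $G\in H^0(I(d))$ be general. By Bertini's theorem, the curve $F_0+G=0$ is smooth away from $z_0$. At $z_0$ its equation is $y^p-x^q$ plus terms of higher weight. It therefore has type $(p,q;d)$, which proves (i). The last sentence of the theorem follows on substituting $\mu(t)=\sqrt t$.

\subsection{Non-existence}
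Let $C$ have type $(p,q;d)$. By fact (4), we can choose coordinates in which its strict transform lies in $|A|$. This strict transform is irreducible. Intersecting it with the strict transform of any other irreducible curve $F=0$ gives $\nu(F)\le d\deg F$. The equation of $C$ itself has value $pq$. Since $\nu$ and the degree are additive on products,
\[
p\,\mu(t)\le\max\{d,\ pq/d\}.
\]
From $g\ge0$ we get $d\ge p+1$ and $d^2>(p-1)(q-1)\ge pq/3$. The latter gives $q/d<\sqrt{3t}$. By \eqref{eq:square},
\[
\frac{pq}d\le d-3+\frac{p+1}d+\frac qd<d+\sqrt{3t}.
\]
Thus $p\,\mu(t)<d+\sqrt{3t}$, which proves (ii).\qed

\begin{thebibliography}{99}

\bibitem{BCG} J.~Bodn\'ar, D.~Celoria and M.~Golla, \emph{Cuspidal curves and Heegaard Floer homology}, Proc. Lond. Math. Soc. \textbf{112} (2016); arXiv:1409.3282.

\bibitem{BHL} M.~Borodzik, M.~Hedden and C.~Livingston, \emph{Plane algebraic curves of arbitrary genus via Heegaard Floer homology}, Comment. Math. Helv. \textbf{92} (2017). Numbering follows the arXiv version.

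\bibitem{Ca} E.~Casas-Alvero, \emph{Singularities of plane curves}, Cambridge University Press, 2000.

\bibitem{DHKRS} M.~Dumnicki, B.~Harbourne, A.~K\"uronya, J.~Ro\'e and T.~Szemberg, \emph{Very general monomial valuations of $\mathbb P^2$ and a Nagata type conjecture}, Comm. Anal. Geom. \textbf{25} (2017).

\bibitem{Ev} J.~D.~Evans, \emph{Weighted Seshadri constants and ellipsoid embeddings}, arXiv:2605.27574.

\bibitem{FLMN1} J.~Fern\'andez de Bobadilla, I.~Luengo, A.~Melle-Hern\'andez and A.~N\'emethi, \emph{On rational cuspidal projective plane curves}, Proc. London Math. Soc. \textbf{92} (2006).

\bibitem{FLMN2} J.~Fern\'andez de Bobadilla, I.~Luengo, A.~Melle-Hern\'andez and A.~N\'emethi, \emph{Classification of rational unicuspidal projective curves whose singularities have one Puiseux pair}, in: Real and complex singularities, Trends Math., Birkh\"auser, 2007.

\bibitem{Hb} B.~Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. \textbf{349} (1997).

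\bibitem{Ht} R.~Hartshorne, \emph{Generalized divisors on Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ. \textbf{26} (1986).

\bibitem{Mc} D.~McDuff, \emph{The Hofer conjecture on embedding symplectic ellipsoids}, J. Differential Geom. \textbf{88} (2011).

\bibitem{MSch} D.~McDuff and F.~Schlenk, \emph{The embedding capacity of $4$-dimensional symplectic ellipsoids}, Ann. of Math. \textbf{175} (2012).

\bibitem{MS1} D.~McDuff and K.~Siegel, \emph{Singular algebraic curves and infinite symplectic staircases}, arXiv:2404.14702.

\bibitem{MS2} D.~McDuff and K.~Siegel, \emph{Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing}, arXiv:2412.00561.

\bibitem{OAI} OpenAI, \emph{Nagata's conjecture for plane curves}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{Or} S.~Yu.~Orevkov, \emph{On rational cuspidal curves. I. Sharp estimate for degree via multiplicities}, Math. Ann. \textbf{324} (2002).

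\bibitem{Te} J.~Tevelev, \emph{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\end{thebibliography}
\end{document}
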